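\documentclass{amsart}
\usepackage{amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\BHT}{\mathrm{BHT}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\FF}{\mathbf F}
\newcommand{\qq}{\mathbf q}
\newcommand{\En}{\mathcal E}
\newcommand{\TT}{\mathcal T}
\newcommand{\JJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Uniform bounds for matrix slopes]{Uniform bounds for bilinear Hilbert transforms with matrix slopes in the full range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
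Let $K$ be a smooth Calder\'on--Zygmund kernel on $\R^d$. We show that the operator $\int f_1(x-t)f_2(x+\beta t)K(t)\,dt$ is bounded from $L^{p_1}\times L^{p_2}$ to $L^p$ for all $p_1,p_2\in(1,\infty)$, and hence for every $p>\frac12$. The bound is uniform over all matrices $\beta$ for which $\|\beta\|$ and $\|(I+\beta)^{-1}\|$ are bounded, so $\beta$ may degenerate at different rates in different directions. For $p<1$ we determine exactly the families of slopes on which the bounds are uniform, and we find the exponent with which the norm blows up otherwise. The proof combines a log-determinant energy for triangular forms with a density increment argument on rectangles.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a Calder\'on--Zygmund kernel on $\R^d$. By this we mean a distribution whose Fourier transform is a function with $|\partial^\gamma\widehat K(\xi)|\le C_\gamma|\xi|^{-|\gamma|}$ for all $\gamma$. The bilinear Hilbert transform with kernel $K$ and slope $\beta\in\R^{d\times d}$ acts on Schwartz functions by
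\[
\BHT_\beta[f_1,f_2](x):=\int_{\R^d}f_1(x-t)f_2(x+\beta t)K(t)\,dt .
\]
Our subject is the inequality
\begin{equation}\label{eq:bound}
\|\BHT_\beta[f_1,f_2]\|_{L^p}\le C\|f_1\|_{L^{p_1}}\|f_2\|_{L^{p_2}},\qquad p^{-1}=p_1^{-1}+p_2^{-1},
\end{equation}
and the dependence of its constant on $\beta$.

For $d=1$ and $K=\mathrm{p.v.}\,1/t$, Lacey and Thiele \cite{LT1,LT2} proved \eqref{eq:bound} for fixed non-degenerate $\beta$ and $p>\frac23$. The first bounds that are uniform as $\beta\to0$ are due to Thiele \cite{Th}, Grafakos and Li \cite{GL}, and Li \cite{Li}. Uraltsev and Warchalski \cite{UW} obtained a constant independent of $\beta\in(0,1]$ whenever $p_1,p_2\in(1,\infty)$ and $p>\frac23$. Di Plinio \cite{DP} extended their theorem to multipliers singular along a line. Recently Alves and Grafakos removed the restriction $p>\frac23$ in \cite{AG1} (see also \cite{X1,X2}) and found the sharp dependence on the slope in \cite{AG2}. This settles the problem on the line for $p_1,p_2\in(1,\infty)$.

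For $d\ge2$ there are many more ways to degenerate. Individual degenerate cases in the plane were treated by Demeter and Thiele \cite{DT} and by Kova\v c \cite{Ko}, and uniform bounds in a discrete model appear in \cite{Wa}. Fraccaroli, Saari and Thiele \cite{FST} proved uniform bounds for $2<p_1,p_2,p'<\infty$ under a quasiconformality hypothesis, which forces all singular values of $\beta$ to be comparable. The extension of their result to other exponents is left open in \cite{DP}. For odd homogeneous kernels and $p>1$, uniform bounds follow by the method of rotations from the recent estimates for the triangular Hilbert transform \cite{OA,X3}. That method relies on Minkowski's inequality and gives nothing for $p<1$. We know of no uniform bound in the literature with $d\ge2$ and $p<1$.

Our main result covers all dimensions, all kernels and all $p_1,p_2\in(1,\infty)$. It needs no quasiconformality.

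\begin{theorem}\label{thm:main}
Let $d\ge1$, $\kappa\ge1$ and $p_1,p_2\in(1,\infty)$. Then \eqref{eq:bound} holds for all real matrices $\beta$ with $\|\beta\|\le\kappa$ and $\|(I+\beta)^{-1}\|\le\kappa$. The constant depends only on $d,K,\kappa,p_1,p_2$.
\end{theorem}

The hypothesis holds with $\kappa=1$ for every contraction satisfying $\beta t\cdot t\ge0$ for all $t$. Thus the main theorem of \cite{UW} is the case $d=1$, $p>\frac23$.

We deduce Theorem \ref{thm:main} from a statement about two arbitrary slopes. For matrices $A_1,A_2$ with $A_1-A_2$ invertible, put
\begin{gather*}
\BHT_{A_1,A_2}[f_1,f_2](x):=\int_{\R^d}f_1(x+A_1t)f_2(x+A_2t)K(t)\,dt,\\
B:=(A_1-A_2)^{-1}A_2,\qquad D:=\det(I+BB^T)^{1/2}.
\end{gather*}

\begin{theorem}\label{thm:two}
Let $p_1,p_2\in(1,\infty)$ with $p<2$, and let $\eps>0$. Then
\[
\|\BHT_{A_1,A_2}\|_{L^{p_1}\times L^{p_2}\to L^p}\le C\,D^{\max(\frac1p-1,\,0)+\eps},\qquad C=C(d,K,p_1,p_2,\eps).
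\]
If $p<1$ and $K$ is not supported at the origin, this norm is at least $cD^{\frac1p-1}$, with $c=c(d,K,p_1,p_2)>0$. In that case the bounds are uniform on a family of pairs $(A_1,A_2)$ if and only if $\|B\|$ is bounded on the family.
\end{theorem}

We have not removed the factor $D^\eps$, which is unnecessary for $d=1$ and $p<1$ by \cite{AG2}. Also, our argument reaches $p\ge2$ only through duality. This is the only reason for the hypothesis $\|\beta\|\le\kappa$ in Theorem \ref{thm:main}.

\subsection{Applications}

Take $d=2$ and $K(t)=\mathrm{p.v.}\,(t_1+it_2)^{-2}$, and let $\beta$ be multiplication by a complex number. This gives the bilinear Beurling transforms of \cite{FST}. By Theorem \ref{thm:main} they are bounded for all $p_1,p_2\in(1,\infty)$, uniformly for $\beta$ in compact subsets of $\mathbb C\setminus\{-1\}$. The same theorem covers $\beta=\operatorname{diag}(\beta_1,\dots,\beta_d)$ with unrelated $\beta_i\in[0,1]$, as well as nilpotent slopes.

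The choice $A_1=\operatorname{diag}(1,0)$, $A_2=\operatorname{diag}(0,1)$ gives the twisted paraproduct, and Theorem \ref{thm:two} yields the range of \cite{Ko}. It shows in addition that these bounds persist, uniformly, under all small perturbations of $A_1$ and $A_2$.

\subsection{Triangular representation and its symmetry}

The substitution $x\mapsto(A_1-A_2)x$ preserves the operator norm. We may therefore assume that $A_2=B$ and $A_1=B':=I+B$. To three bounded real functions we associate the triple $\FF=(F,G,H)$ of kernels
\begin{equation}\label{eq:FGH}
F(x,y)=f_1(x+B'y),\quad G(y,z)=f_2(By-z),\quad H(z,x)=f_3(-Bx-B'z).
\end{equation}

On the domain of the $f_j$ we use the Euclidean norm $|w|_B:=|(I+BB^T)^{-1/2}w|$. The word \emph{ball}, the distance $\dist_B$ and the uncentered maximal operator $M$ always refer to this norm. A ball of radius $\ell$ has measure comparable to $D\ell^d$. The matrix $(I+BB^T)^{-1/2}(I\ \,B)$ has orthonormal rows. Each of the three linear maps in \eqref{eq:FGH} is $(I\ \,B)$ composed with an invertible map that does not depend on $B$. Hence:
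\begin{itemize}
\item[(P)] Each of the three maps sends normalized Lebesgue measure on a cube of side $\ell$ in $\R^{2d}$ to a measure supported in a ball of radius $C\ell$. Its density is $\lesssim(D\ell^d)^{-1}$ everywhere and $\gtrsim(D\ell^d)^{-1}$ on the concentric ball of radius $c\ell$.
\end{itemize}

Let $\mu_{q,r}$ be normalized Lebesgue measure on the \emph{box} $q+[-\frac r2,\frac r2]^d$. Let $h^i_q(x)$ be the sign of the $i$-th coordinate of $x-q$. For any triple of bounded kernels and $\qq=(q_0,q_1,q_2)\in\R^{3d}$ put
\[
\lambda(\FF;\qq,r):=\sum_{i=1}^d\Big|\iiint FGH\;h^i_{q_0}(x)h^i_{q_1}(y)h^i_{q_2}(z)\,d\mu_{q_0,r}(x)\,d\mu_{q_1,r}(y)\,d\mu_{q_2,r}(z)\Big|.
\]
The kernels \eqref{eq:FGH} and the sum $x+y+z$ are invariant under translation by $(-B's,s,Bs)$ for $s\in\R^d$. Let $R\in\{1,2,4,\dots\}$ be a parameter. By the invariance,
\[
\lambda_k(w):=\fint_{[-\ell/2,\ell/2]^d}\lambda\big(\FF;(q_0,q_1,\zeta-q_0-q_1),\ell/R\big)\,d\zeta,\qquad \ell=2^{-k},
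\]
depends on $(q_0,q_1)$ only through $w=q_0+B'q_1$.

\begin{proposition}\label{prop:rep}
There are Schwartz kernels $K_n$ converging to $K$ as tempered distributions whose operators $\mathsf T_n$ satisfy
\[
\Big|\int\mathsf T_n[f_1,f_2]f_3\Big|\lesssim_N\sum_{R=1,2,4,\dots}R^{-N}\sum_{k\in\Z}\int_{\R^d}\lambda_k(w)\,dw .
\]
This holds for every $N$ and all bounded integrable $f_j$, uniformly in $n$ and $B$.
\end{proposition}

\subsection{Outline of the argument}

We prove two estimates for the positive quantities $\lambda_k$. The first is of local $L^2$ type.

\begin{theorem}\label{thm:L2}
Let $\Omega\subsetneq\R^d$ be open, possibly empty. Let $C_0\ge1$ and $m_j:=\sup_{\R^d\setminus\Omega}M(f_j^2)$. Then
\[
\sum_{k}\int_{\dist_B(w,\R^d\setminus\Omega)\le C_02^{-k}}\lambda_k(w)\,dw\lesssim_{C_0}R^C\int\prod_{j=1}^3\min\big(m_j,M(f_j^2)\big)^{1/2}.
\]
\end{theorem}

The second is of local $L^1\times L^1\times L^\infty$ type, with an arbitrarily small power loss. It is the core of the paper.

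\begin{theorem}\label{thm:L1}
There are constants $c,C_1$, depending only on $d$, with the following property. Let $\eps>0$ and $0<\delta\le c/D$. Let $J$ be a ball of radius $2^{-k_0}$, and let $E_1,E_2\subset C_1J$ have measure at least $\delta|J|$. Then there is a function $g\ge0$ with $\int g\lesssim_\eps\log(1/\delta)|E_2|$ such that
\[
\sum_{k\ge k_0}\int_J\lambda_k\lesssim_\eps R^C\delta^{-\eps}\Big(|E_1|\min\big(1,\,D\sup_{\{f_3\ne0\}}Mg\big)+\delta|J|\Big)
\]
for all $R$, whenever $|f_1|\le\1_{E_1}$ and $|f_2|\le\1_{E_2}$ on $C_1J$, and $|f_3|\le1$.
\end{theorem}

We regard $F,G,H$ as integral operators, so that $\lambda$ becomes a trace. This trace is controlled by the increments of a convex energy under subdivision of the boxes, and the increments telescope over scales. The resulting bound needs only the Schatten norms $\|F\|_{S^4}$, $\|G\|_{S^4}$ and $\|H\|_{S^2}$. The $S^4$ norm of a sparse kernel is as small as its average unless the kernel is unusually dense on a rectangle. We therefore remove dense rectangles, scale by scale, and treat them at a higher density level.

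The removals make the energy jump, and the main difficulty is to bound these jumps by the removed mass. Two devices achieve this. All removals take place in the domain of $f_1$ or $f_2$, so that every $y$-fiber of a small removed set is small. Large $x$- and $z$-fibers are compensated by weights.

Several ideas come from earlier work. Telescoping energies for entangled forms go back to Kova\v c \cite{Ko}. The use of a convex trace functional of $FF^*+H^*H$ comes from the work on the triangular Hilbert transform \cite{OA}; we prove the version that we need from scratch. Control of four-cycle counts by the absence of dense rectangles is in the spirit of \cite{KM,AFKLM}. A selection with increasing thresholds and an averaging identity are used on the line in \cite{AG1,AG2}, there together with wave packet analysis. Our fiberwise weights are related to Bernicot's decomposition \cite{Be}.

We now show how the two estimates give the main results.

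\begin{proof}[Proof of Theorem \ref{thm:two}]
\emph{Upper bound.} By Fatou's lemma it suffices to treat $\mathsf T_n$. Let $E_1,E_2,E_3$ have finite positive measure, let $U$ be their union, and let $|f_j|\le\1_{E_j}$. Put
\[
\delta_0:=\frac cD\prod_{j=1}^3\frac{|E_j|}{|U|},\qquad\Omega:=\{M\1_U>\delta_0^2\},\qquad\text{so that }|\Omega|\lesssim\delta_0^{-2}|U|.
\]
Take a Whitney cover of $\Omega$ by balls $J$ of radii $2^{-k_J}$. Thus the balls $C_1J$ lie in $\Omega$ and have bounded overlap, and $\dist_B(w,\R^d\setminus\Omega)\le C_02^{-k_J}$ on $J$. The pairs $(w,k)$ covered by Theorem \ref{thm:L2} contribute
\[
\lesssim R^C\int\min(\delta_0^2,M\1_U)^{3/2}\lesssim R^C\delta_0|U|
\]
to $\sum_k\int\lambda_k$. Every other pair has $w\in J$ and $k\ge k_J$ for some $J$.

On each $J$ apply Theorem \ref{thm:L1} with $\delta=\delta_0^3$ to the sets $E_j\cap C_1J$, each enlarged by a subset of $J$ of measure $\delta|J|$. Let $g$ be the sum of the resulting functions. Since $\delta|\Omega|\lesssim\delta_0|U|\le|E_1||E_2|/|U|$, we have $\int g\lesssim\log(1/\delta_0)|E_2|$. The set
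\[
E_3':=\Big\{w\in E_3:Mg(w)\le C|E_3|^{-1}\textstyle\int g\Big\}
\]
has measure at least $|E_3|/2$. For $|f_3|\le\1_{E_3'}$ and every $\eps>0$, Proposition \ref{prop:rep} gives
\[
\Big|\int\mathsf T_n[f_1,f_2]f_3\Big|\lesssim\delta_0^{-\eps}\min\Big(\frac{D|E_1||E_2|}{|E_3|},\,|E_1|,\,|E_2|,\,\sqrt{|E_1||E_3|},\,\sqrt{|E_2||E_3|}\Big).
\]
The first two entries are what we have just proved. The third follows from the second by exchanging $f_1$ and $f_2$ and reflecting $t$. This replaces $B$ by $-B'$ and changes $D$ by a bounded factor. The last two follow from Theorem \ref{thm:L2} with $\Omega=\emptyset$, H\"older's inequality and the maximal theorem.

Taking geometric means, we can replace the minimum by
\[
D^{\max(\theta_1+\theta_2-1,0)}|E_1|^{\theta_1}|E_2|^{\theta_2}|E_3|^{1-\theta_1-\theta_2}
\]
for any $(\theta_1,\theta_2)$ in the pentagon with vertices $(1,1)$, $(1,0)$, $(\frac12,0)$, $(0,\frac12)$, $(0,1)$. Moreover $\delta_0^{-\eps}\lesssim D^\eps(\max|E_j|/\min|E_j|)^{3\eps}$. At an interior point the last factor is absorbed by moving $(\theta_1,\theta_2)$ by $O(\eps)$. So $\mathsf T_n$ is of restricted weak type, with the asserted constant, in the open pentagon. This is the range $p_1,p_2\in(1,\infty)$, $p<2$.

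Finally we use the bilinear Marcinkiewicz theorem \cite{GLLZ}: restricted weak type bounds at three non-collinear H\"older triples imply strong bounds in the open triangle that they span, with a constant controlled by the largest of the three. Applied to small triangles, it gives the upper bound.

\emph{Lower bound.} The kernel $K$ is smooth away from $0$. Pick $t_0\ne0$ with $K(t_0)\ne0$. Let $f_1,f_2\ge0$ be fixed bumps supported close enough to $t_0$ and to $0$. Then
\[
|\BHT_{B',B}[f_1,f_2](x)|\gtrsim\phi(x):=\int f_1(x+B't)f_2(x+Bt)\,dt .
\]
We have $\int\phi=\int f_1\int f_2$, and $\phi(x)\lesssim|\{t:|t|\le C,\ |x+Bt|\le C\}|\lesssim D^{-1}$. Hence $\int\phi^p\ge\|\phi\|_\infty^{p-1}\int\phi\gtrsim D^{1-p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $(A_1,A_2)=(-I,\beta)$ we have $B=(I+\beta)^{-1}-I$, so Theorem \ref{thm:two} covers $p<2$. If $p\ge2$, then $p_2'<2$, and
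\[
\int\BHT_\beta[f_1,f_2]f_3=\int\BHT_{-I-\beta,-\beta}[f_1,f_3]f_2 .
\]
The operator on the right has $B=\beta$. By Theorem \ref{thm:two} it maps $L^{p_1}\times L^{p'}$ to $L^{p_2'}$, uniformly for $\|\beta\|\le\kappa$.
\end{proof}

\subsection{Structure of the paper}

Section \ref{sec:rep} proves Proposition \ref{prop:rep}. Section \ref{sec:energy} develops the energy method for kernels that may vary from cube to cube, and proves Theorem \ref{thm:L2}. Section \ref{sec:tree} contains the estimate for functions without dense rectangles. Section \ref{sec:forest} decomposes general functions and proves Theorem \ref{thm:L1}.

\subsection{Notation}

Constants never depend on $B$ or $R$, and the exponent in $R^C$ depends only on $d$. In Sections \ref{sec:tree} and \ref{sec:forest} there is a small parameter $\eta$. There we put $L:=\log(1/\eta)$ and write $a\lessapprox b$ for $a\le C(RL)^Cb$. Sets are measurable, the kernels $F,G,H$ are real, and cubes are axis-parallel. The side length of $Q$ is $\ell(Q)=2^{-k(Q)}$. We write $\langle\phi\rangle_J$ for the average of $\phi$ over $J$. We denote Schatten norms by $\|\cdot\|_{S^q}$, and we write $F_x$ for the kernel $F$ with the variable $x$ frozen.

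\section{Triangular representation}\label{sec:rep}

\begin{proof}[Proof of Proposition \ref{prop:rep}]
Let $\omega_{i,r}$ be the density of $h^i_0\mu_{0,r}$. The Fourier transform of $\omega_{i,1}$ does not vanish on $\{|\xi|_\infty\le\frac12,\ |\xi_i|\ge\frac1{16}\}$. Choose smooth functions $\chi_i$ supported in these sets with $\sum_{k,i}\chi_i(2^{-k}\xi)=1$ for $\xi\ne0$. Define
\[
\widehat\theta_{k,i}(\xi):=\widehat K(2^k\xi)\chi_i(\xi)\,\widehat\omega_{i,1}(\xi)^{-3},\qquad\widehat K_n(\xi):=\widehat K(\xi)\sum_{|k|\le n}\sum_i\chi_i(2^{-k}\xi).
\]
Then $|\theta_{k,i}|\lesssim_N\sum_RR^{-N-d}\1_{[-R/2,R/2]^d}$, uniformly in $k$. With $r=2^{-k}$,
\[
K_n(t)=\sum_{|k|\le n}\sum_i\int r^{-d}\theta_{k,i}(\zeta/r)\,(\omega_{i,r}*\omega_{i,r}*\omega_{i,r})(t-\zeta)\,d\zeta .
\]

Write $\omega=\omega_{i,r}$ and fix $q_1$ and $\zeta$. Put $q_2=\zeta-q_0-q_1$ and $t=x+y+z$. Then
\[
\int\omega(x-q_0)\omega(z-q_2)\,dq_0=(\omega*\omega)(t-\zeta-(y-q_1)).
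\]
For fixed $y$, the change of variables from $(x,z)$ to $t$ and $w=-Bx-B'z$ preserves measure. It turns $FGH$ into $f_1(w+B't)f_2(w+Bt)f_3(w)$. Integrating in $y$ last, we obtain
\begin{multline*}
\int\!\!\iiint FGH\;\omega(x-q_0)\omega(y-q_1)\omega(z-q_2)\,dx\,dy\,dz\,dq_0\\
=\iint f_1(w+B't)f_2(w+Bt)f_3(w)\,(\omega*\omega*\omega)(t-\zeta)\,dt\,dw .
\end{multline*}
Now take absolute values inside the $q_0$ integral, insert the bound for $\theta_{k,i}$, and put $\ell=Rr$.
\end{proof}

\section{Energies and the space of cubes}\label{sec:energy}

\subsection{Generalities on trace functionals}

Let $\varphi(t):=t-\log(1+t)$, so that
\begin{equation}\label{eq:phi}
\tfrac12\big(\tfrac t{1+t}\big)^2\le\varphi(t)\le\min(t,t^2),\qquad t\ge0 .
\end{equation}
Consider $\tr\varphi(T)$ on positive trace class operators. Its first and second derivatives in self-adjoint directions $V,V'$ are
\[
\tr\big(T(1+T)^{-1}V\big)\qquad\text{and}\qquad\tr\big((1+T)^{-1}V(1+T)^{-1}V'\big).
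\]
The second expression is an inner product, whose norm we denote by $\|V\|_T$. In particular $\tr\varphi$ is convex. The quantity $\tr(AVA'V)$ is increasing in each of $A,A'\ge0$, and inversion reverses the operator order. Hence $T\mapsto T(1+T)^{-1}$ is operator monotone, and
\begin{equation}\label{eq:mono}
1+T'\le\theta(1+T)\quad\Longrightarrow\quad\|V\|_T\le\theta\|V\|_{T'} .
\end{equation}

Given finite measures $\mu_0,\mu_1,\mu_2$, we regard a triple of bounded kernels as operators
\[
F:L^2(\mu_1)\to L^2(\mu_0),\qquad G:L^2(\mu_2)\to L^2(\mu_1),\qquad H:L^2(\mu_0)\to L^2(\mu_2).
\]
Put
\[
T_0=FF^*+H^*H,\quad T_1=GG^*+F^*F,\quad T_2=HH^*+G^*G,\quad P_v=T_v(1+T_v)^{-1}.
\]
The \emph{vertex energies} are $\En_v:=\tr\varphi(T_v)$. The \emph{edge energies} are $\tr\varphi(FF^*)$, $\tr\varphi(GG^*)$ and $\tr\varphi(HH^*)$. An edge energy is also a vertex energy, at either end of the edge, of the triple whose other two kernels are zero.

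Write $T_0=\Xi\Xi^*$, where $\Xi=(F,H^*)$ has rows $\Xi_x=(F_x,H_x)\in L^2(\mu_1)\oplus L^2(\mu_2)$. Then $\En_0=\tr\varphi(\Xi\Xi^*)=\tr\varphi(\Xi^*\Xi)$, and
\[
\Xi\Xi^*=\int F_y\otimes F_y\,d\mu_1(y)+\int H_z\otimes H_z\,d\mu_2(z),\qquad\Xi^*\Xi=\int\Xi_x\otimes\Xi_x\,d\mu_0(x).
\]
Thus every energy is convex in each of the three measures separately.

\begin{lemma}\label{lem:trace}
Let $a_n,b_n,c_n$, $n\ge0$, be positive sequences decreasing to $0$, each by a factor of at most $2$ per step. Suppose that $\|F\|\le a_0$, $\|G\|\le b_0$ and $\|H\|\le c_0$. Let $P_{v,n}$ be formed from the triple $(F/a_n,G/b_n,H/c_n)$. Then for real functions $|h_v|\le1$,
\[
|\tr(h_0Fh_1Gh_2H)|\lesssim\sum_{n\ge0}a_nb_nc_n\sum_{v=0}^2\tr(P_{v,n}h_vP_{v,n}h_v).
\]
\end{lemma}

\begin{proof}
Truncate the singular value decompositions of $F,G,H$ to the singular values at most $a_n,b_n,c_n$. The corresponding trace is the original one for $n=0$, and it tends to $0$ as $n\to\infty$. Its change from $n$ to $n+1$ is a sum of three terms.

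After normalizing $a_n=b_n=c_n=1$, each term is, up to a cyclic permutation, $\tr(h_0F'h_1G'h_2H')$. Here $F',G',H'$ are spectral parts of $F,G,H$ of norm at most $1$, and the non-zero singular values of $H'$ are at least $\frac12$. Let $H'=\mathsf U|H'|$ be the polar decomposition. By operator monotonicity, $F'F'^*\le2FF^*(1+FF^*)^{-1}\le2P_0$. In the same way $|H'|^2\le2P_0$, $G'^*G'\le2P_2$ and $\mathsf U\mathsf U^*\le4H'H'^*\le8P_2$. So the term is bounded by
\[
\big\||H'|h_0F'\big\|_{S^2}\|G'h_2\mathsf U\|_{S^2}\le8\,\tr(P_0h_0P_0h_0)^{1/2}\tr(P_2h_2P_2h_2)^{1/2}.\qedhere
\]
\end{proof}

We write $\En(\FF;\qq,r)$ for an energy formed with the measures $\mu_v=\mu_{q_v,r}$. Its \emph{increment} is
\[
\Delta\En(\FF;\qq,r):=\mathbb E\,\En(\FF;\qq+\tfrac r4\mathbf e,\tfrac r2)-\En(\FF;\qq,r),
\]
where $\mathbf e=(e_0,e_1,e_2)$ is uniformly distributed in $\{-1,1\}^{3d}$. Each $\mu_v$ is the mean of the measures on its $2^d$ children, so $\Delta\En\ge0$ by Jensen's inequality. Let $\nabla^v_i$ be the forward difference of step $r/2$ in the $i$-th coordinate of $q_v$.

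\begin{lemma}\label{lem:gap}
The following statements hold, as do their cyclic permutations.
\begin{enumerate}
\item For $h=h^i_{q_0}$ we have $\tr(P_0hP_0h)=\|\Xi^*h\Xi\|_{\Xi^*\Xi}^2\lesssim\Delta\En_0$.
\item Suppose that $\|F\|,\|H\|\le2^n$ at the four points involved in $\nabla^1_i\nabla^2_j\En_0$. Then $|\nabla^1_i\nabla^2_j\En_0|$ is at most $C(n+1)^2$ times the sum of the increments of the edge energies at these points.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The identity follows from $P_0=\Xi(1+\Xi^*\Xi)^{-1}\Xi^*$. Let $V(\nu):=\int\Xi_x\otimes\Xi_x\,d\nu$. For $e\in\{-1,1\}^d$ let $\mu^e:=\mu_{q_0+re/4,r/2}\le2^d\mu_0$. By Taylor's formula and \eqref{eq:mono}, replacing $\mu_0$ by $\mu^e$ raises $\En_0$ on average by at least
\[
c\,\mathbb E\|V(\mu^e-\mu_0)\|_{V(\mu_0)}^2\ge c\,\|V(h\mu_0)\|_{V(\mu_0)}^2 .
\]
Here we used that $h\mu_0$ is the mean of $\pm(\mu^e-\mu_0)$, the sign being the $i$-th coordinate of $e$. Subdividing $\mu_1$ and $\mu_2$ afterwards does not lower the mean energy.

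(2) Let $\mu_1',\mu_2'$ be the shifted measures. Write $T_0=T'(\mu_1)+T''(\mu_2)$ and
\[
T_{st}:=T'\big((1-s)\mu_1+s\mu_1'\big)+T''\big((1-t)\mu_2+t\mu_2'\big).
\]
The mixed difference is the integral of $\partial_s\partial_t\tr\varphi(T_{st})$ over $[0,1]^2$. It is therefore bounded by
\[
\int_0^1\!\!\int_0^1\|T'(\mu_1'-\mu_1)\|_{T_{st}}\|T''(\mu_2'-\mu_2)\|_{T_{st}}\,ds\,dt .
\]
The shift is half a side length. Hence $\mu_1'-\mu_1=h\mu_1+h'\mu_1'$, where $h,h'$ are the sign functions of the two boxes in direction $i$. We also have
\[
1+T'(\mu_1')\le\min(s^{-1},1+4^n)(1+T_{st}).
\]
Apply \eqref{eq:mono}, and then part (1) at the vertex $1$ of the triple $(F,0,0)$. This bounds $\|T'(h'\mu_1')\|_{T_{st}}$ by $C\min(s^{-1},1+4^n)$ times the square root of an edge increment. The same holds for $h\mu_1$ with $1-s$ in place of $s$, and for the second factor with $t$ in place of $s$. Integration in $s$ and $t$ gives the claim.
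\end{proof}

\subsection{Cubes, windows and trees}

Fix a translate of the dyadic grid in $\R^{2d}$, with variables $(q_0,q_1)$. Let $Q$ be a dyadic cube of side $\ell$ and center $(c_0,c_1)$, and put $c_2=-c_0-c_1$. The \emph{windows} of $Q$ are
\[
W_v(Q):=c_v+[-100\ell,100\ell]^d,\qquad v=0,1,2 .
\]
They increase with $Q$. At a fixed scale, the products of any two of them have bounded overlap. By (P), the three maps in \eqref{eq:FGH} send the products of the windows into one ball $J_Q$ of radius $C\ell$, centered at $c_0+B'c_1$. Put
\[
\Lambda_Q(\FF):=\int_Q\fint_{[-\ell/2,\ell/2]^d}\lambda\big(\FF;(q_0,q_1,\zeta-q_0-q_1),\ell/R\big)\,d\zeta\,dq_0\,dq_1 .
\]
This is a seminorm in each kernel. For the triple \eqref{eq:FGH} it equals $\int_Q\lambda_{k(Q)}(q_0+B'q_1)$.

A \emph{tree} with top $Q_0$ is a finite family of dyadic subcubes of $Q_0$ that contains all dyadic cubes between any of its members and $Q_0$. For dyadic cubes in $\R^{2d}$ or in $\R^d$, we write $Q\sim Q'$ if $\ell(Q')\in\{\ell(Q),\ell(Q)/2\}$ and the centers are within $10\ell(Q)$ in the maximum norm. A function of $Q$ is \emph{monotone} if it does not decrease on passing to subcubes.

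\begin{lemma}\label{lem:trees}
Let $\sigma_Q\ge0$ be monotone and vanish unless $Q\subset Q_0$. Put $\sigma^*:=\sup_Q\sigma_Q\1_Q$.
\begin{enumerate}
\item We have $\sum_{Q\sim Q'}|Q||\sigma_Q-\sigma_{Q'}|\lesssim\int\sigma^*$. In particular, for a tree $\TT$ with top $Q_0$, the pairs $Q\sim Q'$ with exactly one member in $\TT$ satisfy $\sum|Q|\lesssim|Q_0|$.
\item Suppose that the values of $\sigma$ on a tree $\TT$ with top $Q_0$ are powers of $2$. Then $\TT$ splits into maximal trees on which $\sigma$ is constant. Their tops satisfy $\sum|Q|\sigma_Q\le2\int\max_{Q\in\TT}\sigma_Q\1_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the layer cake formula we may assume that $\sigma$ is the indicator of the family of all subcubes of $Q_0$. A contributing pair then has $\ell(Q)\le2\ell(Q_0)$ and lies within $C\ell(Q)$ of $\partial Q_0$. The sum over scales is a geometric series. The indicator of a tree is a difference of two monotone indicators, which gives the second assertion.

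(2) Along nested tops, $\sigma$ at least doubles at each step.
\end{proof}

\subsection{Telescoping}

Suppose that each dyadic cube $Q$ carries a triple $\FF_Q$, and that all but finitely many of these are zero. For $Q\sim Q'$ define the \emph{jump}
\[
\mathrm j(Q,Q'):=\sup|\En(\FF_Q;\qq,r)-\En(\FF_{Q'};\qq,r)|.
\]
The supremum is over the six energies and over all boxes of side $r\ge\ell(Q)/2R$ that lie in $W_v(Q)\cap W_v(Q')$, $v=0,1,2$. The \emph{total jump} is $\JJ:=\sum_{Q\sim Q'}|Q|\,\mathrm j(Q,Q')$.

\begin{proposition}\label{prop:tele}
Let $a_n,b_n,c_n$ be as in Lemma \ref{lem:trace}. Suppose that $\|F_Q\|\le a_0$, $\|G_Q\|\le b_0$ and $\|H_Q\|\le c_0$ for all boxes of side at least $\ell(Q)/2R$ in the windows of $Q$. Let $\JJ_n$ be the total jump of the triples $(F_Q/a_n,G_Q/b_n,H_Q/c_n)$. Then
\[
\sum_Q\Lambda_Q(\FF_Q)\lesssim R^2\sum_{n\ge0}(n+1)^2a_nb_nc_n\JJ_n .
\]
\end{proposition}

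\begin{proof}
Fix $n$, and let $\FF_Q$ now denote the rescaled triples. Their operator norms are at most $2^n$. Let $\JJ(\ell)$ be the part of $\JJ_n$ with $\ell(Q)=\ell$. For an energy $\En$, and with $\qq=(q_0,q_1,\zeta-q_0-q_1)$, put
\[
\Sigma_\ell(\zeta):=\sum_{\ell(Q)=\ell}\int_Q\En(\FF_Q;\qq,\ell/R),\qquad\Delta_\ell(\zeta):=\sum_{\ell(Q)=\ell}\int_Q\Delta\En(\FF_Q;\qq,\ell/R).
\]
Let $\zeta_\ell$ be uniformly distributed in $[-\ell/2,\ell/2]^d$. By Lemmas \ref{lem:trace} and \ref{lem:gap}(1), it suffices to prove for each vertex energy that
\begin{equation}\label{eq:diss}
\sum_\ell\mathbb E\,\Delta_\ell(\zeta_\ell)\lesssim R^2(n+1)^2\JJ_n .
\end{equation}

Translating any one of the variables $q_v$ by $\zeta'$ maps the plane $q_0+q_1+q_2=\zeta$ onto the plane with $\zeta+\zeta'$, and it preserves $dq_0\,dq_1$. After the subdivision in the definition of $\Delta\En$, replace $\FF_Q$ by the triple of the cube of side $\ell/2$ that contains the new point $(q_0,q_1)$. This costs one jump. Thus for $|\zeta|_\infty\le\ell/2$,
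\begin{equation}\label{eq:step}
\Delta_\ell(\zeta)\le\mathbb E\,\Sigma_{\ell/2}\big(\zeta+\tfrac\ell{4R}(e_0+e_1+e_2)\big)-\Sigma_\ell(\zeta)+C\JJ(\ell).
\end{equation}

\emph{Edge energies.} For a fixed triple, an edge energy does not depend on one of the three variables. Translating that variable gives $|\Sigma_{\ell/2}(\zeta')-\Sigma_{\ell/2}(0)|\lesssim\JJ(\ell/2)$ for $|\zeta'|_\infty\le\ell$. So \eqref{eq:step} with $\zeta=0$ telescopes, and $\sum_\ell\Delta_\ell(0)\lesssim\JJ_n$.

Let $\mathcal G(\ell)$ be the sum, over the three edges and over $\ell(Q)=\ell$, of the integral of $\Delta\En(\FF_Q;\cdot,\ell/R)$ over all values of the two relevant variables with $|q_v-c_v|_\infty\le4\ell$. These two variables determine a point of the plane $q_0+q_1+q_2=0$, and this point lies in a cube $Q'$ of side $\ell$ with $Q\sim Q'$. Replacing $\FF_Q$ by $\FF_{Q'}$ costs two jumps. Since increments are non-negative, we conclude that
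\begin{equation}\label{eq:edge}
\sum_\ell\mathcal G(\ell)\lesssim\JJ_n .
\end{equation}

\emph{Vertex energies.} Let $\En=\En_v$, and let $v',v''$ be the other two vertices. The variable $\zeta_\ell$ has the law of $\zeta_{\ell/2}+\frac\ell4e_3$, with an independent sign vector $e_3$. So the mean of the first term on the right of \eqref{eq:step} is $\mathbb E\,\Sigma_{\ell/2}(\zeta_{\ell/2}+\frac\ell{4R}\mathbf n)$, where $\mathbf n=e_0+e_1+e_2+Re_3\in\Z^d$ has a symmetric law.

Consider the second difference
\[
\Sigma_{\ell/2}(\zeta+\tfrac\ell{4R}\mathbf n)+\Sigma_{\ell/2}(\zeta-\tfrac\ell{4R}\mathbf n)-2\Sigma_{\ell/2}(\zeta),\qquad|\zeta|_\infty\le\ell/4 .
\]
It is a signed sum of $O(R^2)$ second differences $\nabla_i\nabla_j\Sigma_{\ell/2}(\zeta')$ of step $\ell/4R$, with $|\zeta'|_\infty\le5\ell/4$. This step is half the side of the boxes at scale $\ell/2$. We realize the first difference by translating $q_{v'}$ and the second by translating $q_{v''}$. Up to jumps, the integrand is then $\nabla_i^{v'}\nabla_j^{v''}\En_v$ for a single triple. By Lemma \ref{lem:gap}(2),
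\[
|\nabla_i\nabla_j\Sigma_{\ell/2}(\zeta')|\lesssim\JJ(\ell/2)+(n+1)^2\mathcal G(\ell/2).
\]
Therefore
\[
\mathbb E\Delta_\ell(\zeta_\ell)\le\mathbb E\Sigma_{\ell/2}(\zeta_{\ell/2})-\mathbb E\Sigma_\ell(\zeta_\ell)+CR^2(n+1)^2\big(\JJ(\ell)+\JJ(\ell/2)+\mathcal G(\ell/2)\big).
\]
Summing over $\ell$ and using \eqref{eq:edge} gives \eqref{eq:diss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L2}]
First let $\TT$ be a tree with top $Q_0$. Suppose that for each $Q\in\TT$ the $L^2$ averages of $F,G,H$ over the corresponding products of windows are at most $1$. Put $\FF_Q=\FF$ on $\TT$ and $\FF_Q=0$ elsewhere. Take $a_n=b_n=c_n=CR^d2^{-n/2}$. By \eqref{eq:phi}, the energies of the rescaled triples are $O(2^n)$. Lemma \ref{lem:trees}(1) gives $\JJ_n\lesssim2^n|Q_0|$. Hence $\sum_{Q\in\TT}\Lambda_Q(\FF)\lesssim R^C|Q_0|$ by Proposition \ref{prop:tele}.

In general we may restrict to a finite interval of scales. Let $I^*\subset\R^d$ be a dyadic cube of the largest of them. Consider the cubes $Q\subset\R^d\times I^*$ of these scales that contain a point with $\dist_B(q_0+B'q_1,\R^d\setminus\Omega)\le C_0\ell(Q)$. They form a union of trees with disjoint tops. The sum to be estimated is at most $|I^*|^{-1}\sum_Q\Lambda_Q(\FF)$.

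By (P), for each such $Q$ the three $L^2$ averages are
\[
\lesssim\min\big(m_j,M(f_j^2)(q_0+B'q_1)\big)^{1/2}\qquad\text{for all }(q_0,q_1)\in Q .
\]
Discard the tops on whose windows one of the kernels vanishes. On the other trees, replace each average by its maximum over the ancestors, rounded up to a power of $2$. Apply Lemma \ref{lem:trees}(2) to the product of these three monotone functions, and apply the first paragraph to each resulting tree. Integration in $q_1$ cancels the factor $|I^*|^{-1}$.
\end{proof}

\section{The single tree estimate}\label{sec:tree}

From now on $0<\eta\le c/D$, with a small constant $c=c(d)$. We state definitions and auxiliary facts for $f_1$ and the map $x+B'y$. Each has a counterpart for $f_2$, obtained by replacing $x$ by $-z$ and $B'$ by $B$.

\begin{definition}
Let $\eta\le\alpha\le1$. A decreasing sequence of sets $S_k\subset\R^d$, $k\ge k_0$, is \emph{$(\alpha,\eta)$-spread} if the following two conditions hold.
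\begin{itemize}
\item[(S1)] If $k\ge k_0$, and each of $X,Y$ lies in a cube of side $200\cdot2^{-k}$, then
\[
\iint_{X\times Y}\1_{S_k}(x+B'y)\,dx\,dy\le\alpha|X||Y|+\eta^{100}2^{-2kd}.
\]
\item[(S2)] For $k>k_0$, the set $S_{k-1}\setminus S_k$ is a union of sets of measure at least $\eta^{200}2^{-kd}$, each contained in a ball of radius $C2^{-k}$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:tree}
Let $\TT$ be a tree with top $Q_0$, and let $k_0=k(Q_0)$. For $j=1,2$ let $(S^j_k)_{k\ge k_0}$ be $(\alpha_j,\eta)$-spread with respect to the map of $f_j$. Let $|f_1|,|f_2|,|H|\le1$ and $X,Y,Z\subset\R^d$. Put
\[
\FF_k:=\Big((f_1\1_{S^1_k})(x+B'y)\1_X(x)\1_Y(y),\ (f_2\1_{S^2_k})(By-z)\1_Z(z),\ H(z,x)\Big).
\]
Suppose that for all $Q\in\TT$ the densities of $X,Y,Z$ in $W_0(Q),W_1(Q),W_2(Q)$ are at most $\sigma_0,\sigma_1,\sigma_2\in[\eta,1]$, respectively. Then
\[
\sum_{Q\in\TT}\Lambda_Q(\FF_{k(Q)})\lessapprox\alpha_1\alpha_2\sigma_0\sigma_1\sigma_2|Q_0| .
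\]
\end{theorem}

The proof occupies the rest of this section.

\subsection{Fiberwise weights}

Let $I^0$ be the second factor of $Q_0$. For a dyadic cube $I\subset I^0$, let $W(I)$ be the concentric cube of side $200\ell(I)$. Put
\[
u_I(x):=\max\Big(1,\ \max_{I\subset I'\subset I^0}\frac1{\alpha_1\sigma_1}\fint_{W(I')}\1_{S^1_{k_0}}(x+B'y)\1_Y(y)\,dy\Big).
\]
Define $\tilde u_I(z)$ in the same way from $\alpha_2$ and $S^2_{k_0}$. We write $u_Q=u_I$ and $\tilde u_Q=\tilde u_I$ when $I$ is the second factor of $Q$. These functions are monotone in $I$ and take values in $[1,\eta^{-2}]$.

Let $u^*(x,q):=\sup_{I\ni q}u_I(x)$. Integrate the weak $(1,1)$ inequality in $q$ over the levels between $1$ and $\eta^{-2}$, and then use (S1) at scale $k_0$. This gives
\begin{equation}\label{eq:ustar}
\int_{X\cap W_0(Q_0)}\int_{I^0}u^*(x,q)\,dq\,dx\lesssim L\sigma_0|Q_0| .
\end{equation}
The same holds for $\tilde u$, $Z$ and $\sigma_2$. Now apply the weak $(1,1)$ inequality in $\R^{2d}$, in the variables $(q_0,q_1)$ and $(q_2,q_1)$ respectively. For large $C$, it shows that the cubes violating
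\begin{equation}\label{eq:uav}
\langle\1_Xu_Q\rangle_{W_0(Q)}\le CL\sigma_0,\qquad\langle\1_Z\tilde u_Q\rangle_{W_2(Q)}\le CL\sigma_2
\end{equation}
cover at most half of $Q_0$. The part of $\TT$ inside a maximal violating cube again satisfies the hypotheses of the theorem. By iteration and a geometric series, we may assume that \eqref{eq:uav} holds on all of $\TT$.

\subsection{A Rademacher--Menshov decomposition}

We split $\1_{S_k}$, where $S_k=S^1_k$, into $O(L)$ parts whose changes can be paid for by their own mass. Put
\[
\chi_k(w):=D^{-1}2^{kd}(1+2^k|w|_B)^{-2d},\qquad t_k:=\chi_k*\1_{S_{k-1}\setminus S_k}.
\]
If $k(Q)=k$, the values of $t_{k+1}$ at any two points of $J_Q$ are comparable. By (S2), $t_k\ge\eta^{202}$ on $S_{k-1}\setminus S_k$. These sets are disjoint. So for every ball $J$ of radius at least $2^{-k_0}$,
\begin{equation}\label{eq:ticks}
\sum_{k>k_0}\int_Jt_k\le\int\sup_{k>k_0}\chi_k*\1_J\lesssim|J| .
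\end{equation}

For $w\in S_k$, let $\tau(w)$ be the first index with $w\notin S_{\tau(w)}$, and put
\[
r_k(w):=\sum_{k<k'\le\tau(w)}t_{k'}(w).
\]
If there is no such index, put $r_k(w)=\infty$. Off $S_k$ put $r_k=0$. Thus $r_k\ge\eta^{202}$ on $S_k$. Let
\[
\psi_0(r):=\min(1,\max(r-1,0)),\qquad\psi_l(r):=\psi_0(2^lr)-\psi_0(2^{l-1}r)\quad(l\ge1).
\]
Then $\1_{S_k}=\sum_{0\le l\le CL}\psi_l(r_k)$. It suffices to treat one value of $l$, and likewise one term of the corresponding decomposition of $\1_{S^2_k}$.

Write $f_{1,k}:=f_1\psi_l(r_k)$ and $\vartheta_k:=\min(1,2^lt_{k+1})$. If $l=0$, let $\phi_k:=\1_{S_k}$. If $l\ge1$, let $\phi_k$ be the indicator of the set where $\psi_l(r_k)$ or $\psi_l(r_{k+1})$ is non-zero. In both cases
\begin{equation}\label{eq:change}
|f_{1,k}|,\,|f_{1,k+1}|\le\phi_k\le\1_{S_k},\qquad|f_{1,k}-f_{1,k+1}|\lesssim\vartheta_k\phi_k .
\end{equation}
For $Q\in\TT$ and $k=k(Q)$ define
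\[
\mathfrak c_1(Q):=\Big(\sup_{J_Q}\vartheta_k\Big)\Big(\langle\phi_k\rangle_{J_Q}+\frac1{\alpha_1\sigma_0\sigma_1}\big\langle\phi_k(x+B'y)\1_X(x)\1_Y(y)\big\rangle_{W_0(Q)\times W_1(Q)}\Big).
\]
Define $f_{2,k}$ and $\mathfrak c_2(Q)$ in the same way. We claim that
\begin{equation}\label{eq:cost}
\sum_{Q\in\TT}|Q|\,\mathfrak c_j(Q)\lesssim|Q_0| .
\end{equation}

By (P), for each $k$ and each $\phi\ge0$,
\begin{equation}\label{eq:overlap}
\sum_{Q\subset Q_0,\ k(Q)=k}|Q|\langle\phi\rangle_{J_Q}\lesssim|Q_0|\langle\phi\rangle_{CJ_{Q_0}} .
\end{equation}
If $l=0$, the second factor in $\mathfrak c_1(Q)$ is $O(1)$ by (S1). Then \eqref{eq:cost} follows from \eqref{eq:overlap} and \eqref{eq:ticks}.

Let $l\ge1$. The function $\psi_l$ vanishes outside $(2^{-l},2^{2-l})$, and $r_k-r_{k+1}=t_{k+1}$ for $k<\tau<\infty$. At a given point, the indices $k$ for which both $r_k$ and $r_{k+1}$ lie in this interval therefore have $\sum\vartheta_k\le3$. At most two other indices have $\phi_k\ne0$. Thus $\sum_k\vartheta_k\phi_k\le5\cdot\1_{S_{k_0}}$. Move $\vartheta_k$ inside the two averages in $\mathfrak c_1(Q)$. The first is then summed by \eqref{eq:overlap}. The second is summed by the bounded overlap of the windows and (S1) at scale $k_0$. This proves \eqref{eq:cost}.

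\subsection{Normalized operators}

For the rest of this section we use the measures
\[
\mu_0=\sigma_0^{-1}\1_X\mu_{q_0,r},\qquad\mu_1=\sigma_1^{-1}\1_Y\mu_{q_1,r},\qquad\mu_2=\sigma_2^{-1}\1_Z\mu_{q_2,r}.
\]
In the language of Section \ref{sec:energy}, this means multiplying each kernel by the square roots of the two relevant densities. For $Q\in\TT$ and $k=k(Q)$, let $\FF_Q$ be the triple
\begin{equation}\label{eq:norm}
\Big(\frac{F^\circ(x,y)}{\sqrt{u(x)}},\ \frac{G^\circ(y,z)}{\sqrt{\tilde u(z)}},\ H^\circ(z,x)\sqrt{u(x)\tilde u(z)}\Big)
\end{equation}
with
\[
F^\circ=\alpha_1^{-1}f_{1,k}(x+B'y),\quad G^\circ=\alpha_2^{-1}f_{2,k}(By-z),\quad H^\circ=H,\quad u=u_Q,\quad\tilde u=\tilde u_Q .
\]
For $Q\notin\TT$ let $\FF_Q=0$. The product of the three kernels and the three densities is the integrand that we want, divided by $\alpha_1\alpha_2\sigma_0\sigma_1\sigma_2$. So we must prove that
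\begin{equation}\label{eq:goal}
\sum_Q\Lambda_Q(\FF_Q)\lessapprox|Q_0| .
\end{equation}

Fix $Q\in\TT$, with $k=k(Q)$, and fix boxes of side at least $\ell(Q)/2R$ in its windows. The three measures then have mass $\lessapprox1$. Put
\[
F^\sharp:=\alpha_1^{-1}\1_{S^1_k}(x+B'y),\qquad G^\sharp:=\alpha_2^{-1}\1_{S^2_k}(By-z).
\]
Call a triple $(F,G,H)$ of the form \eqref{eq:norm} \emph{admissible} if $|F^\circ|\le F^\sharp$, $|G^\circ|\le G^\sharp$, $|H^\circ|\le1$, and
\[
1\le u\le\eta^{-2},\qquad\int F^\sharp(x,y)\,d\mu_1(y)\lessapprox u(x),\qquad\int u\,d\mu_0\lessapprox1,
\]
together with the corresponding conditions on $\tilde u$. By \eqref{eq:uav}, $\FF_Q$ is admissible.

Let $N=2^n$. Set
\[
a_n=b_n=\Theta\min\big(N^{-1/4},(\eta N)^{-1/2}\big),\qquad c_n=\Theta N^{-1/2},
\]
where $\Theta\ge1$ is chosen below. Then $a_n^{-4}\le N$ if $N\le\eta^{-2}$, and $a_n^{-2}\le\eta N$ otherwise. In the next lemma, $T_v$, $P_v$ and the energies refer to the rescaled triple $(F/a_n,G/b_n,H/c_n)$.

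\begin{lemma}\label{lem:adm}
For an admissible triple, $\|F\|_{S^4},\|G\|_{S^4},\|H\|_{S^2}\lessapprox1$, and all energies are $\lessapprox N$. Moreover, let $0\le\phi\le\1_{S^1_k}$, put $\Phi:=\alpha_1^{-1}\phi(x+B'y)$, and let $\Psi$ be a kernel with $|\Psi|\le\Phi/\sqrt u$. Then:
\begin{enumerate}
\item for every $x$, and every operator $P$ on $L^2(\mu_1)$ with $0\le P\le1$ and $P\le T_1$,
\[
a_n^{-2}\langle P\Psi_x,\Psi_x\rangle\lessapprox N\|\Phi_x\|_{L^1(\mu_1)};
\]
\item $a_n^{-2}\tr(P_0\Psi\Psi^*)\lessapprox N\big(\|\Phi\|_{L^1(\mu_0\otimes\mu_1)}+\langle\phi\rangle_{J_Q}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (S1) and the layer cake formula, all $\xi,\psi\ge0$ satisfy
\begin{equation}\label{eq:rect}
\iint F^\sharp\,\xi(x)\psi(y)\,d\mu_0\,d\mu_1\le\|\xi\|_1\|\psi\|_1+CR^{2d}\eta^{97}\|\xi\|_\infty\|\psi\|_\infty .
\end{equation}
Let $0\le\psi\le\eta^{-1}$. The function $F^\sharp\psi$ is at most $\eta^{-1}\|\psi\|_1$. By \eqref{eq:rect}, its integral over the set where it exceeds $2\|\psi\|_1$ is $\lessapprox\eta^{96}$. Hence
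\[
\|F^\sharp\psi\|_{L^2(\mu_0)}^2\lessapprox\|\psi\|_1^2+\|\psi\|_1 .
\]
The same bound holds for $(G^\sharp)^*\psi$. Take $\psi=\Phi_x$, and use $u\ge1$ and $\|\Phi_x\|_1\lessapprox u(x)$. This yields
\begin{equation}\label{eq:row}
\|F\Psi_x\|_2^2+\|G^*\Psi_x\|_2^2\lessapprox\frac{\|\Phi_x\|_1^2+\|\Phi_x\|_1}{u(x)}\lessapprox\|\Phi_x\|_1 .
\end{equation}

Choose $\Psi=F$ and $\Phi=F^\sharp$, and integrate in $x$. We get $\|F\|_{S^4}^4\lessapprox\|F^\sharp\|_1\lessapprox1$. Also $\|F\|_{S^2}^2\le\eta^{-1}\|F^\sharp\|_1\lessapprox\eta^{-1}$. The same bounds hold for $G$, and $\|H\|_{S^2}^2\le\int u\,d\mu_0\int\tilde u\,d\mu_2\lessapprox1$. Convexity of $\tr\varphi$ and \eqref{eq:phi} now bound the energies by
\[
\lessapprox\min(a_n^{-4},\eta^{-1}a_n^{-2})+c_n^{-2}\lesssim N .
\]

If $N>\eta^{-2}$, both (1) and (2) follow from $P,P_0\le1$ and $|\Psi|^2\le\eta^{-1}\Phi$. So let $N\le\eta^{-2}$. Then (1) follows from $P\le T_1$ and \eqref{eq:row}.

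For (2) we combine two bounds. Let $\Phi^{(0)}(x)=\int\Phi\,d\mu_1$ and $\Phi^{(1)}(y)=\int\Phi\,d\mu_0$; both are $\lessapprox\eta^{-1}$. Apply \eqref{eq:rect} first in the variables $(x',y')$ and then in $(x,y)$:
\begin{align*}
\|\Psi\|_{S^4}^4&\le\iint\Phi(x,y)\Big(\iint F^\sharp(x',y')\Phi(x',y)\Phi(x,y')\,d\mu_0(x')\,d\mu_1(y')\Big)d\mu_0(x)\,d\mu_1(y)\\
&\lessapprox\iint F^\sharp(x,y)\,\Phi^{(0)}(x)\Phi^{(1)}(y)\,d\mu_0\,d\mu_1+\eta^{95}\lessapprox\|\Phi\|_1^2+\eta^{95}.
\end{align*}
By \eqref{eq:phi}, $\|P_0\|_{S^2}^2\le2\En_0\lessapprox N$. So the left side of (2) is at most
\[
a_n^{-2}\|P_0\|_{S^2}\|\Psi\|_{S^4}^2\lessapprox N\|\Phi\|_1+\eta^{45}.
\]

On the other hand, $P_0\le T_0$, and the kernel of $T_0$ is $\lessapprox\eta^{-4}$ pointwise. For \emph{every} $y$ in the box, $x\mapsto x+B'y$ is a translation that maps $W_0(Q)$ into $J_Q$. Hence
\[
\Phi^{(1)}(y)\lessapprox\eta^{-2}D\langle\phi\rangle_{J_Q}\le\eta^{-3}\langle\phi\rangle_{J_Q}.
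\]
So the left side of (2) is also $\lessapprox a_n^{-2}\eta^{-4}\int(\Phi^{(1)})^2\,d\mu_1\lessapprox\eta^{-11}\langle\phi\rangle_{J_Q}^2$. Since $\min(\eta^{45},\eta^{-11}m^2)\le m$ for all $m\ge0$, the claim follows.
\end{proof}

By the lemma we can fix $\Theta\lessapprox1$ so that the norm hypothesis of Proposition \ref{prop:tele} holds.

\subsection{The jumps}

We show that $\JJ_n\lessapprox N|Q_0|$. The pairs $Q\sim Q'$ with exactly one member in $\TT$ contribute $\lessapprox N|Q_0|$, by Lemmas \ref{lem:adm} and \ref{lem:trees}(1).

Let $Q\sim Q'$ both belong to $\TT$, and fix boxes as in the definition of $\mathrm j(Q,Q')$. Join $\FF_Q$ to $\FF_{Q'}$ by interpolating $F^\circ,G^\circ,u,\tilde u$ linearly. The boxes lie in the windows of both cubes, and the sets $S^j_k$ decrease. So all triples on this path are admissible for $Q$. We bound the derivative of an energy of the rescaled triple along the path, one variable at a time. Admissibility survives replacing kernels by zero, so it suffices to consider vertex energies.

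\emph{The change of $F^\circ$.} This occurs only when $k(Q')=k(Q)+1$, and it affects only $\En_0$ and $\En_1$. Let $k=k(Q)$ and $\Phi=\alpha_1^{-1}\phi_k(x+B'y)$. By \eqref{eq:change},
\[
|F|\le\Phi/\sqrt u,\qquad|\dot F|\lesssim\Big(\sup_{J_Q}\vartheta_k\Big)\Phi/\sqrt u .
\]
The derivatives are
\[
\dot\En_1=2a_n^{-2}\int\langle P_1F_x,\dot F_x\rangle\,d\mu_0(x),\qquad\dot\En_0=2a_n^{-2}\tr(P_0F\dot F^*).
\]
By the Cauchy--Schwarz inequality and Lemma \ref{lem:adm}, both are $\lessapprox N\mathfrak c_1(Q)$.

\emph{The change of $u$.} Here $\dot F_x=-\frac{\dot u}{2u}F_x$ and $\dot H_x=\frac{\dot u}{2u}H_x$. We differentiate $\En_0$ in the form $\tr\varphi(\Xi^*\Xi)$, where $\Xi$ now belongs to the rescaled triple. The mixed terms in $F_x$ and $H_x$ cancel. Each of the three derivatives is therefore bounded by an expression of the form
\[
\int\frac{|\dot u(x)|}{u(x)}\Big(a_n^{-2}\langle PF_x,F_x\rangle+c_n^{-2}\|H_x\|_{L^2(\mu_2)}^2\Big)\,d\mu_0(x).
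\]
For $\En_1$ we take $P=P_1$, and for $\En_2$ we take $P=0$. For $\En_0$ we take the compression of $\Xi^*\Xi(1+\Xi^*\Xi)^{-1}$ to $L^2(\mu_1)$, which is at most $1$ and at most $a_n^{-2}F^*F\le T_1$. By Lemma \ref{lem:adm}(1) and admissibility, the bracket is $\lessapprox Nu(x)$. So the derivatives are
\[
\lessapprox N\sigma_0^{-1}\big\langle\1_X|u_Q-u_{Q'}|\big\rangle_{W_0(Q)} .
\]
Multiply by $|Q|$ and sum over the pairs. Given $x$ and the second factors $I\sim I'$, only boundedly many pairs have $x\in W_0(Q)$. By Lemma \ref{lem:trees}(1) in $\R^d$ and \eqref{eq:ustar}, the sum is
\[
\lessapprox\frac N{\sigma_0}\int_{X\cap W_0(Q_0)}\ \sum_{\substack{I\sim I'\\I,I'\subset I^0}}|I|\,|u_I(x)-u_{I'}(x)|\,dx\lessapprox N|Q_0| .
\]

The changes of $G^\circ$ and $\tilde u$ are symmetric to these. Together with \eqref{eq:cost}, this proves $\JJ_n\lessapprox N|Q_0|$. Proposition \ref{prop:tele} now gives
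\[
\sum_Q\Lambda_Q(\FF_Q)\lessapprox|Q_0|\sum_{n\ge0}(n+1)^2\min(1,\eta^{-1}2^{-n/2})\lessapprox|Q_0| .
\]
This is \eqref{eq:goal}, and Theorem \ref{thm:tree} is proved. \qed

\section{Forest estimates}\label{sec:forest}

\subsection{Removing two density hypotheses}

\begin{corollary}\label{cor:tree}
In Theorem \ref{thm:tree}, drop the hypotheses on the densities of $Y$ and $Z$. Then
\[
\sum_{Q\in\TT}\Lambda_Q(\FF_{k(Q)})\lessapprox\alpha_1\alpha_2\sigma_0\,|Y\cap W_1(Q_0)|\,|Z\cap W_2(Q_0)|+\eta|Q_0| .
\]
\end{corollary}

\begin{proof}
Let $\sigma_{1,Q}$ be the least power of $2$ that is at least $\eta$ and at least the density of $Y$ in $W_1(Q')$ for all $Q\subset Q'\subset Q_0$. Define $\sigma_{2,Q}$ likewise from $Z$. Apply Lemma \ref{lem:trees}(2) to $\sigma_{1,Q}\sigma_{2,Q}$, and apply Theorem \ref{thm:tree} to each resulting tree. The sum is
\[
\lessapprox\alpha_1\alpha_2\sigma_0\iint_{W_1(Q_0)\times W_2(Q_0)}(\eta+m_Y(q_1))(\eta+m_Z(q_2))\,dq_1\,dq_2 .
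\]
Here $m_Y,m_Z$ are the standard Hardy--Littlewood maximal functions of the indicators of $Y\cap W_1(Q_0)$ and $Z\cap W_2(Q_0)$. The weak $(1,1)$ inequality gives $\int_{W_1(Q_0)}m_Y\lesssim\eta\ell(Q_0)^d+L|Y\cap W_1(Q_0)|$, and similarly for $m_Z$.
\end{proof}

\subsection{Selection of dense rectangles}

For sets $X,Y$ of finite measure put
\[
\rho(w):=|\{y\in Y:w-B'y\in X\}|.
\]
Then $\int\rho=|X||Y|$, and $\int_S\rho=\iint_{X\times Y}\1_S(x+B'y)$ for every set $S$. Moreover
\begin{equation}\label{eq:average}
\rho(x+B'y)=\int_{\R^d}\1_{X-B's}(x)\1_{Y+s}(y)\,ds .
\end{equation}
The counterpart for $f_2$ is $\rho(By-z)=\int\1_{Y+s}(y)\1_{Z+Bs}(z)\,ds$.

\begin{definition}
Let $0<\gamma\le\alpha\le1$ and $\ell=2^{-k}$. An \emph{$(\alpha,\gamma)$-piece of scale $k$} is a set $S$ contained in a ball of radius $C\ell$, together with sets $X,Y$ and a number $\nu$, such that $Y$ lies in a cube of side $200\ell$ and
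\[
|S|\ge\gamma\ell^d,\qquad\nu\ge\gamma\ell^d,\qquad\rho\ge\nu\ \text{ on }S,\qquad\alpha\int\rho\le C\log(1/\gamma)\,\nu|S| .
\]
\end{definition}

A piece remains a piece when $\gamma$ is decreased.

\begin{lemma}\label{lem:select}
Let $|S|<\infty$, $k_0\in\Z$ and $\eta\le\alpha\le1$. There are disjoint $(\alpha,\eta^{200})$-pieces $S_a\subset S$, of scales $k_a\ge k_0$, such that the sequence $S\setminus\bigcup_{k_a\le k}S_a$, $k\ge k_0$, is $(\alpha,\eta)$-spread. If $\alpha=1$, no pieces are needed.
\end{lemma}

\begin{proof}
We go through the scales $k=k_0,k_0+1,\dots$ in order. Let $\ell=2^{-k}$, and suppose that the current remainder $S'$ violates (S1) for some $X,Y$. This cannot happen if $\alpha=1$. Then
\[
\int_{S'}\rho>\alpha\int\rho+\eta^{100}\ell^{2d}.
\]
The function $\rho$ is $O(\ell^d)$ and is supported in a ball of radius $C\ell$. Since $\eta\le c/D$, the set where $\rho<\eta^{102}\ell^d$ contributes at most $\frac12\eta^{100}\ell^{2d}$ to the left side. The other values of $\rho$ lie in $O(L)$ dyadic ranges. So there is $\nu\ge\eta^{102}\ell^d$ for which $S_a:=\{w\in S':\nu\le\rho(w)<2\nu\}$ satisfies
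\[
\nu|S_a|\gtrsim L^{-1}\Big(\alpha\int\rho+\eta^{100}\ell^{2d}\Big).
\]
As $\nu\lesssim\ell^d$, we get $|S_a|\ge\eta^{200}\ell^d$. Thus $S_a$ is an $(\alpha,\eta^{200})$-piece of scale $k$.

Remove $S_a$ and repeat. After finitely many removals (S1) holds at scale $k$, and we pass to the next scale. Condition (S2) holds by construction.
\end{proof}

\subsection{Summation over two families of pieces}

We now work in the setting of Theorem \ref{thm:L1}. After a dyadic dilation, (P) provides a cube $Q_0\subset\R^{2d}$ of side $1$ with $J_{Q_0}\subset C_1J$ and $|J|\approx D$, such that
\begin{equation}\label{eq:lift}
\sum_{k\ge k_0}\int_J\lambda_k\lesssim D\sum_{Q\subset Q_0}\Lambda_Q(\FF).
\end{equation}
We use the dyadic grid generated by $Q_0$. We may assume that $f_j$ vanishes off $E_j$ for $j=1,2$. By monotone convergence we may also restrict the sum over $Q$ to finitely many scales.

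\begin{proposition}\label{prop:forest}
Let $\gamma\le\delta$, $\eta=\gamma^7$ and $\gamma\le\alpha_j\le\alpha_j'\le1$. For $j=1,2$ let $\mathcal A_j$ be a countable family of disjoint $(\alpha_j,\gamma)$-pieces for the map of $f_j$. Assume that they lie in $E_j$ and have non-negative scales. Suppose that each piece $S_a$, $a\in\mathcal A_j$, contains an $(\alpha'_j,\eta)$-spread sequence $(S_{a,k})_{k\ge k_a}$. Let $\FF_k$ be the triple \eqref{eq:FGH} formed from the functions
\[
f_j\sum_{a\in\mathcal A_j,\ k_a\le k}\1_{S_{a,k}}\quad(j=1,2)
\]
and from $f_3$. Put
\[
g:=\alpha_2\sum_{b\in\mathcal A_2}\frac{\rho_b}{\nu_b},\qquad\Gamma:=\min\Big(\|g\|_\infty,\ D\sup_{\{f_3\ne0\}}Mg\Big).
\]
Then $\int g\lesssim L|E_2|$, and
\[
\sum_{Q\subset Q_0}\Lambda_Q(\FF_{k(Q)})\lessapprox\frac{\alpha_1'\alpha_2'}{\alpha_1\alpha_2}\,\frac{|E_1|}D\,\Gamma+\delta .
\]
\end{proposition}

\begin{proof}
The bound on $\int g$ is immediate from the definition of a piece. For $a\in\mathcal A_1$ and $b\in\mathcal A_2$, the functions $f_1\1_{S_a}\nu_a/\rho_a$ and $f_2\1_{S_b}\nu_b/\rho_b$ are bounded by $1$. Let $\FF_k^{a,b,s,s'}$ be the triple of Theorem \ref{thm:tree} formed from these functions, the sequences $S_{a,k}$ and $S_{b,k}$, the kernel $H$ of \eqref{eq:FGH}, and the sets
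\[
X=X_a-B's,\qquad Y=(Y_a+s)\cap(Y_b+s'),\qquad Z=Z_b+Bs' .
\]
By \eqref{eq:average}, the sum that we want is at most
\begin{equation}\label{eq:sum}
\sum_{a,b}\iint\ \sum_{\substack{Q\subset Q_0\\k(Q)\ge k_a,k_b}}\Lambda_Q\big(\FF_{k(Q)}^{a,b,s,s'}\big)\,\frac{ds}{\nu_a}\,\frac{ds'}{\nu_b}.
\end{equation}

Fix $a$ and $s$. For $k(Q)\ge k_a$, let $\sigma_Q$ be the least power of $2$ that is at least $\eta$ and at least the density of $X$ in $W_0(Q')$, for all $Q'\supset Q$ with $k(Q')\ge k_a$. It depends only on the first factor of $Q$, and it takes $O(L)$ values. Split the cubes with $k(Q)\ge k_a$ into maximal trees $\TT$ on which $\sigma$ has a constant value $\sigma_\TT$. Let $Q_\TT$ be their tops. These trees do not depend on $b$ or $s'$.

For each $b$, the cubes of $\TT$ with $k(Q)\ge k_b$ form trees whose tops $Q_1\subset Q_\TT$ all have the same size. We apply Corollary \ref{cor:tree}, with $\alpha_j'$ in place of $\alpha_j$, to those of them that contribute to \eqref{eq:sum}. This produces a main term and an error term $\eta|Q_1|$. When $\sigma_\TT<2\eta$, the main term is $O(\eta|Q_1|)$, and we count it with the errors.

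\emph{Error terms.} For fixed $a,b,s,s'$, the cubes $Q_1$ have overlap $O(L)$. Let $J_a,J_b$ be balls of radii $C2^{-k_a},C2^{-k_b}$ around $S_a,S_b$. Every point $(q_0,q_1)$ of a contributing cube $Q_1$ satisfies $q_0+B'q_1\in J_a\cap J_b$. In addition, $q_1-s$ is within $C2^{-k_a}$ of $Y_a$, and $q_1-s'$ is within $C2^{-k_b}$ of $Y_b$. Integrate first in $s,s'$, and then over $Q_0$ using (P). The errors contribute
\[
\lessapprox\eta\gamma^{-2}D^{-1}\sum_{a,b}|J_a\cap J_b| .
\]
We have $|J_a|\lesssim D\gamma^{-1}|S_a|$, and the $S_a$ are disjoint. So the balls $J_a$ that meet a given $J_b$, and are no larger than it, have total measure $\lesssim D\gamma^{-1}|J_b|$. Also $\sum_b|J_b|\lesssim D^2\gamma^{-1}$. The same holds with $a$ and $b$ exchanged. Hence $\sum_{a,b}|J_a\cap J_b|\lesssim D^3\gamma^{-2}$. Since $D\le\gamma^{-1}$, the errors are $\lessapprox\eta\gamma^{-6}\le\delta$.

\emph{Main terms.} The products $W_1(Q_1)\times W_2(Q_1)$ have bounded overlap. So the main terms coming from $\TT$ add up to
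\[
\lessapprox\alpha_1'\alpha_2'\sigma_\TT\,|Y\cap W_1(Q_\TT)|\,|Z\cap W_2(Q_\TT)| .
\]
Integrate in $s'$ and sum over $b$. By \eqref{eq:average} the result is
\[
\frac{\alpha_1'\alpha_2'}{\alpha_2}\,\sigma_\TT\int_{(Y_a+s)\cap W_1(Q_\TT)}\int_{W_2(Q_\TT)}g(By-z)\,dz\,dy .
\]
The tree $\TT$ contributes only if $f_3$ is non-zero at some point of $J_{Q_\TT}$. In that case the inner integral is $\lesssim\Gamma\,\ell(Q_\TT)^d$ for every $y$.

Next sum over the trees with a fixed value $\sigma_\TT=\sigma\ge2\eta$. Their tops are products $I\times I'$. Here $I$ runs through disjoint cubes in whose windows $X$ has density greater than $\sigma/2$, and $I'$ runs through cubes of the same size as $I$. The weak $(1,1)$ inequality gives $\sigma\sum_I|I|\lesssim|X\cap W_0(Q_0)|$. Summing also over $\sigma$, we get
\[
\lessapprox\frac{\alpha_1'\alpha_2'}{\alpha_2}\,\Gamma\,|(X_a-B's)\cap W_0(Q_0)|\,|(Y_a+s)\cap W_1(Q_0)| .
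\]
Finally, by \eqref{eq:average} and (P), the integral of the product of these two measures against $ds/\nu_a$ is
\[
\frac1{\nu_a}\iint_{W_0(Q_0)\times W_1(Q_0)}\rho_a(x+B'y)\,dx\,dy\lesssim\frac1{D\nu_a}\int\rho_a\lesssim\frac{L|S_a|}{D\alpha_1}.
\]
Summing over $a$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L1}]
Fix an integer $m>3/\eps$. For a family $\mathcal A$ of disjoint pieces, write $\1_{\mathcal A,k}:=\sum_{k_a\le k}\1_{S_a}$. Let $\mathfrak S(\mathcal A_1,\mathcal A_2)$ be the sum over $Q\subset Q_0$ of $\Lambda_Q$, evaluated at the triple formed from $f_1\1_{\mathcal A_1,k(Q)}$, $f_2\1_{\mathcal A_2,k(Q)}$ and $f_3$.

The set $E_1$ is a $(\delta,\delta^2)$-piece of scale $0$. Indeed, take $Y=[0,1]^d$, $X=C_1J-B'Y$ and $\nu=1$. Then $\rho=1$ on $C_1J$, and $\delta\int\rho\lesssim\delta D\lesssim|E_1|$. The same applies to $E_2$. So the sum on the right of \eqref{eq:lift} is $\mathfrak S(\{E_1\},\{E_2\})$.

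Suppose that $\mathcal A_j$ consists of $(\alpha_j,\gamma)$-pieces, for $j=1,2$. Put $\eta=\gamma^7$ and $\alpha_j'=\min(1,\delta^{-1/m}\alpha_j)$. Apply Lemma \ref{lem:select} to each piece of $\mathcal A_j$, starting from its own scale, with threshold $\alpha_j'$. Let $\mathcal A_j'$ be the family of all new pieces. They are disjoint $(\alpha'_j,\gamma^{1400})$-pieces, and there are none if $\alpha_j'=1$. The differences $\1_{\mathcal A_j,k}-\1_{\mathcal A_j',k}$ are sums of indicators of spread sequences, as in Proposition \ref{prop:forest}. Expanding the product of the two differences, we obtain
\begin{multline*}
\mathfrak S(\mathcal A_1,\mathcal A_2)\le\mathfrak S(\mathcal A_1',\mathcal A_2)+\mathfrak S(\mathcal A_1,\mathcal A_2')+\mathfrak S(\mathcal A_1',\mathcal A_2')\\
+C(RL)^C\big(\delta^{-2/m}D^{-1}|E_1|\,\Gamma+\delta\big).
\end{multline*}

Iterate this inequality, starting from $(\{E_1\},\{E_2\})$. Each step raises at least one of $\alpha_1,\alpha_2$ by the factor $\delta^{-1/m}$. So the iteration stops after at most $2m$ steps and produces $O_m(1)$ terms. In all of them $L\lesssim_m\log(1/\delta)$. Let $g$ be the sum of the functions that Proposition \ref{prop:forest} provides for these terms. It depends neither on $R$ nor on the $f_j$, and $\int g\lesssim_m\log(1/\delta)|E_2|$. Together with \eqref{eq:lift}, this proves the theorem with the second entry of the minimum.

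For the first entry, replace $E_2$ by $C_1J$, which is a $(1,\delta^2)$-piece of scale $0$ with $\rho\le1$ and $\nu=1$. Run the same iteration with $\alpha_2=1$. Then $\mathcal A_2'$ is always empty and $\|g\|_\infty\le1$, so $\Gamma\le1$ in every term.
\end{proof}

\end{document}
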